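\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=15cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cT}{\mathcal T}
\newcommand{\II}{I\hspace{-0.1cm}I}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\tr}{\operatorname{tr}}

\title[Convex disks with prescribed metric]{Convex disks in hyperbolic space with prescribed metric and conformal structure at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h$ be a complete metric on the disk, of bounded geometry and with curvature pinched in $(-1,0)$, and let $\sigma$ be a point of the universal Teichm\"uller space. We prove that $h$ has a unique isometric immersion in $\HH^3$ with bounded principal curvatures and conformal structure at infinity $\sigma$. By the same method, grafting is a bijection from the bounded measured laminations on $\HH^2$ to the universal Teichm\"uller space.
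\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

We study complete, locally convex disks immersed in $\HH^3$. Let $S$ be the open unit disk, equipped with a smooth, complete, conformal metric $h$ whose curvature $K$ satisfies, for some $\epsilon>0$,
\begin{equation}\label{eq:pinch}
-1+\epsilon\le K\le-\epsilon .
\end{equation}
By the Gauss equation, an isometric immersion $f:(S,h)\to\HH^3$ is locally strictly convex. Its hyperbolic Gauss map $G:S\to\CP^1$, which follows the normal rays on the concave side to infinity, is a local diffeomorphism. After a reflection we can assume that $G$ preserves the orientation.

If the principal curvatures are bounded, then $G$ has bounded dilatation. It therefore factors as $G=F\circ w$, where $w$ is a quasiconformal diffeomorphism from $S$ to the unit disk $\DD$ and $F:\DD\to\CP^1$ is holomorphic and locally injective. The boundary value of $w$ is a quasisymmetric homeomorphism, defined up to post-composition by a M\"obius map. It is thus a point of the universal Teichm\"uller space $\cT$, which we call the \emph{conformal structure at infinity} of $f$.

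\begin{theorem}\label{thm:main}
Let $h$ satisfy \eqref{eq:pinch}, assume that each covariant derivative of $K$ is bounded, and let $\sigma\in\cT$. Up to isometries of $\HH^3$, there is a unique isometric immersion $(S,h)\to\HH^3$ with bounded principal curvatures and conformal structure at infinity $\sigma$.
\end{theorem}

The bounds on the derivatives of $K$ are only needed for existence.

In the limit case $K=-1$, smooth surfaces are replaced by pleated ones. A measured geodesic lamination $\lambda$ on $\HH^2$ is \emph{bounded} if the geodesic segments of length $1$ have uniformly bounded transverse measure. Grafting $\HH^2$ along such a lamination gives a conformal disk, and a point $\sigma_\lambda\in\cT$, see Section \ref{ssc:graft}. The following statement is the analog for grafting of Thurston's earthquake theorem for quasisymmetric maps \cite{Thu}.

\begin{theorem}\label{thm:graft}
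The map $\lambda\mapsto\sigma_\lambda$ is a bijection from the set of bounded measured laminations on $\HH^2$ to $\cT$.
\end{theorem}

Boundedness cannot be dropped. Take for $\lambda$ the vertical geodesics of the upper half-plane, with transverse measure $dx$. The grafted metric $(1+1/y)^2dx^2+dy^2/y^2$ is uniformized by $x+iy\mapsto x+i\log(1+y)$. The boundary map is the identity, as it is for $\lambda=0$.

\subsection{Background and motivations}

Schlenker \cite{Sch1} proposed three extensions of the Weyl problem to unbounded convex surfaces in $\HH^3$. The first two concern boundaries of convex sets, and there has been much recent progress on them, see for instance \cite{BDMS,LLR,DS}. The third concerns complete immersed disks, with conformal data on the concave side, and it includes grafting on the hyperbolic disk. It can be phrased as follows.

\begin{question}\label{q:weyl}
Given a complete conformal metric $h$ on the disk with $K\geq-1$, and given $\sigma\in\cT$, is there a unique locally convex isometric immersion of $h$ in $\HH^3$ with conformal structure at infinity $\sigma$?
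\end{question}

Theorems \ref{thm:main} and \ref{thm:graft} give a positive answer, among immersions with bounded bending, for pinched metrics of bounded geometry and for the hyperbolic metric. We do not treat curvature which approaches $0$ or changes sign, nor the dual question on the third fundamental form.

To our knowledge, the earlier answers concern data invariant under a cocompact group. For $K=-1$ the answer is due to Dumas and Wolf \cite{DW}, following the work of Scannell and Wolf \cite{SW} on the dual problem. Existence for constant $K\in(-1,0)$ was proved in \cite{BMS}, and the case of variable curvature was settled recently by Schlenker \cite{Sch2}. We use \cite{DW} and \cite{Sch2} to construct approximate solutions. On the disk, uniqueness cannot be obtained by integrating over the surface, and existence requires estimates which are independent of the genus.

Our approach to uniqueness shares its use of a maximum principle with the work of Chen and Schlenker \cite{CS} on closed convex surfaces in anti-de Sitter spacetimes. They encode a deformation which fixes the induced metric and the left metric by a scalar potential, whose Hessian gives the variation of the shape operator. Convexity and the Gauss equation then yield a maximum principle for this potential. Being pointwise, such an argument has a chance to survive on a non-compact surface.

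In $\HH^3$ there is no left metric, and we use instead a potential $c(x,z)$ depending on two points, $x$ on the surface and $z$ at infinity. It is the Busemann function of the hyperbolic end bounded by the surface. For two immersions with the same data, the Hessian in $x$ of $c_1-c_2$ gives the difference of the shape operators at the critical points $x$ visible from $z$, and there the Gauss equation plays the same role as in \cite{CS}. At the other points we use the mixed derivatives and the sign of $K$.

The potential is also subharmonic in $z$. This lets us adapt the argument of Benoist and Hulin \cite{BH} for harmonic quasi-isometries, which extended Markovi\'c's solution of the Schoen conjecture \cite{Mar}, and obtain the estimates needed for existence.

\subsection{Outline of the paper}

Section 2 collects facts on visual metrics, convex surfaces and grafting. Theorem \ref{thm:main} is proved in Section 3. In Section 4 we apply the method to grafting and prove Theorem \ref{thm:graft}.

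\section{Preliminaries}

\subsection{Visual metrics}

We write the Poincar\'e metric of $\DD$ as $e^{2\phi_0}|dz|^2$. The function $\phi_0$ is positive and proper, and $\Delta\phi_0=e^{2\phi_0}$. Derivatives in $z$ are Euclidean, while distances in $\DD$ are hyperbolic.

Let $F:\DD\to\CP^1$ be holomorphic and locally injective, with Schwarzian derivative $q$, and set $\|q\|=\sup e^{-2\phi_0}|q|$. For $p\in\HH^3$, write the pull-back by $F$ of the visual metric at $p$ as $e^{-2b(p,z)}|dz|^2$. For $p=(\xi,t)$ in the upper half-space,
\begin{equation}\label{eq:b}
e^{b(p,z)}=\frac{|F(z)-\xi|^2+t^2}{2t\,|F'(z)|}.
\end{equation}
Thus $b(\cdot,z)$ is a Busemann function which decreases towards $F(z)$, with Hessian $g_{\HH^3}-db^2$. For $v\in T_p\HH^3$ we have
\begin{equation}\label{eq:bder}
\Delta_zb=e^{-2b},\qquad \partial_z^2b+(\partial_zb)^2=-\frac q2,\qquad
|\nabla_z\partial_vb|=e^{-b}\sqrt{|v|^2-(\partial_vb)^2}.
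\end{equation}
The last identity holds because $-\partial_vb$ is the linear function $\langle v,\cdot\rangle$ on the visual sphere. The sum $b+\phi_0$ is unchanged by automorphisms of $\DD$, so we can always move a given point to $0$.

The next proof uses a formula for the spherical derivative in the manner of Steinmetz \cite{Ste}.

\begin{lemma}\label{lm:schwarzian}
Let $N\ge1$. Assume that for each $z_0\in\DD$ there is $p\in\HH^3$ such that $b(p,\cdot)+\phi_0\le N$ on the ball of radius $2$ around $z_0$. Then $\|q\|\le CN^2$, with $C$ universal.
\end{lemma}

\begin{proof}
Take $z_0=0$ and $p=(0,1)$. Write $F=y_1/y_2$, where the $y_i$ solve $y''+qy/2=0$ and $y_1'y_2-y_1y_2'=1$. Then $2e^{b}=|y_1|^2+|y_2|^2$. By the Cauchy estimates, the $y_i$ and their first two derivatives are bounded by $Ce^{N/2}$ on $\{|z|\le1/2\}$. Since $q=2(y_1''y_2'-y_1'y_2'')$, the norm $\|q\|$ is finite.

As $e^{2\phi_0(0)}=4$, we can now choose $z_0$, and rotate the coordinate, so that $q(0)\le-2\|q\|$. By the Cauchy estimates again, $\operatorname{Re}q\le-\|q\|$ on $[0,r_0]$ for a universal $r_0\in(0,1/2]$. The solution $y=y_1'(0)y_2-y_2'(0)y_1$ has $y(0)=1$ and $y'(0)=0$, and it satisfies $|y|''\ge\frac12\|q\|\,|y|$ on $[0,r_0]$. Hence $\cosh(r_0\sqrt{\|q\|/2})\le|y(r_0)|\le Ce^N$.
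\end{proof}

\subsection{Convex surfaces and their metric at infinity}

Let $f$ be an isometric immersion of $(S,h)$, where $h$ satisfies \eqref{eq:pinch}. Denote by $B>0$ its shape operator and by $\II$ its second fundamental form, so that $\det B=1+K$. The metric at infinity
$$I^*=h((\mathrm{Id}+B)\cdot,(\mathrm{Id}+B)\cdot)\ \ge\ h$$
is, at each $x$, the pull-back by $G$ of the visual metric at $f(x)$. Its curvature is $K/\det(\mathrm{Id}+B)$, see \cite{Eps}. Assume that $B$ is bounded, and set $\psi=w^{-1}:\DD\to S$. Then
$$\psi^*I^*=e^{2\phi}|dz|^2,\qquad \phi(z)=-b(f(\psi(z)),z).$$
The metric $I^*$ is complete, with curvature between $-1$ and a negative constant. By the Schwarz lemma \cite{Yau}, $\phi-\phi_0$ is non-negative and bounded, so $\psi$ is bi-Lipschitz. By the same lemma, $h$ lies between the Poincar\'e metric of $S$ and $1/\epsilon$ times this metric.

We need two known results. We state the first only in the range of curvature that we use.

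\begin{theorem}[{\cite[Theorem 1.2]{Sch2}}]\label{thm:closed}
Given a smooth metric with $-1<K<0$ on a closed surface, and a point of the Teichm\"uller space of this surface, there is an equivariant isometric immersion of the universal cover in $\HH^3$ whose Gauss map induces that point.
\end{theorem}

\begin{theorem}[{\cite[Th\'eor\`eme D]{Lab}, see also \cite{BDMS}}]\label{thm:labourie}
Let $h_n$ be metrics on $S$ satisfying \eqref{eq:pinch} and converging smoothly on compact sets to $h$, and let $f_n:(S,h_n)\to\HH^3$ be isometric immersions. Assume that $f_n(x_0)$ is bounded for some $x_0$, and that the integrals of the mean curvatures over each compact set are bounded. Then a subsequence converges smoothly on compact sets to an isometric immersion of $(S,h)$.
\end{theorem}

\subsection{Grafting}\label{ssc:graft}

We recall Thurston's construction, see \cite{EM,KT,KP}. Bending along a measured lamination $\lambda$ gives a pleated map $f:\HH^2\to\HH^3$. It bounds a hyperbolic end $E$, whose developing map $\dev$ extends $f$. The boundary at infinity of $E$ is the grafted surface $X$, a projective surface with developing map $F$. The end is the union of the normal rays joining each $z\in X$ to a point $\psi(z)\in\HH^2=\partial E$. The projective structure determines $\lambda$ and $\psi$ up to an isometry of $\HH^2$.

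The end $E$ is a CAT$(-1)$ space in which $\partial E$ is convex. For finite $\lambda$ this follows from Reshetnyak's gluing theorem, and the general case follows by approximation.

Each $\zeta\in X$ lies in a round disk $U_\zeta\subset X$, which depends continuously on $\zeta$ and bounds a half-space in $E$. This half-space touches $\partial E$ along a set $\Sigma_\zeta\ni\psi(\zeta)$, which is a leaf or the closure of a component of the complement of $\lambda$. We denote by $f_\zeta$ the orientation-preserving isometry from $\HH^2$ to the corresponding plane of $\HH^3$ which agrees with $f$ on $\Sigma_\zeta$.

The Thurston metric of $X$ is $e^{2\phi}|dz|^2$, where again $\phi(z)=-b(f(\psi(z)),z)$. The Thurston distance between $z$ and $z'$ is at least the length, and at least the transverse measure, of the open segment from $\psi(z)$ to $\psi(z')$. When $X=\DD$, we have Anderson's estimate (see \cite{BBB})
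\begin{equation}\label{eq:anderson}
1\le e^{2(\phi-\phi_0)}\le1+2\|q\|.
\end{equation}

\begin{lemma}\label{lm:bounded}
The lamination $\lambda$ is bounded if and only if $X$ is conformal to $\DD$ and $\psi$ is a quasi-isometry. In this case $\phi-\phi_0$ and $\lambda$ are bounded in terms of the quasi-isometry constants.
\end{lemma}

\begin{proof}
Let $\lambda$ be bounded. For small $t>0$, bending along $t\lambda$ gives the dome of a quasidisk \cite{EMM}, and the corresponding map $\psi$ is a quasi-isometry \cite{EM}. Angle scaling \cite{EMM} gives a quasiconformal map between the surfaces grafted along $t\lambda$ and $\lambda$, which commutes with the projections to $\HH^2$. A quasiconformal self-map of $\DD$ is a quasi-isometry, so one implication follows.

Conversely, let $\psi$ be a quasi-isometry. Since $b(f(\psi(z_0)),z)\le d(\psi(z_0),\psi(z))-\phi_0(z)$, Lemma \ref{lm:schwarzian} and \eqref{eq:anderson} bound $\phi-\phi_0$. The endpoints of a unit segment then have preimages at bounded Thurston distance, which bounds $\lambda$.
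\end{proof}

For $\lambda$ bounded, $\sigma_\lambda$ is defined as the inverse of the boundary value of $\psi$.

We also use the following compactness property. Let $\lambda_n$ be laminations with $X_n=\DD$, such that the $\psi_n$ are uniform quasi-isometries and $\psi_n(0)$ is bounded. Along a subsequence, $\lambda_n$ converges weakly to a bounded lamination. By the continuity of bending \cite[Section 3.11]{EM}, the pleated maps, the pointed ends and the grafted surfaces converge. The identifications $\DD\to X_n$ are conformal and uniformly bi-Lipschitz for the Thurston metrics, so they subconverge too. Hence $\psi_n$, $\phi_n$ and the normalized maps $F_n$ converge locally uniformly to those of the limit.

\section{Proof of the main result}

In this section $h$ satisfies \eqref{eq:pinch}, and we set $a=\sqrt\epsilon$.

\subsection{Rigidity}

Our first goal is the uniqueness statement.

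\begin{proposition}\label{pr:rigidity}
Two isometric immersions of $(S,h)$ with bounded principal curvatures and the same conformal structure at infinity differ by an isometry of $\HH^3$.
\end{proposition}

We start with a single immersion $f$ with $B$ bounded. Since $\det B\ge\epsilon$, we have $B\ge\kappa_0$ for some $\kappa_0>0$. Fix $z\in\DD$, and write $b$ for the function $b(f(\cdot),z)$ on $S$. Let $\theta(x)$ be the angle at $f(x)$ between the normal and the ray to $F(z)$. The formula for the Hessian of a Busemann function gives
\begin{equation}\label{eq:hess}
|\nabla b|=\sin\theta,\qquad \nabla^2b=h-db^2+\cos\theta\,\II,\qquad
d\cos\theta=-\II(\nabla b,\cdot)-\cos\theta\,db .
\end{equation}

The point $\psi(z)$ is a non-degenerate local minimum of $b$, with $\theta=0$. Along a gradient line leaving it, with unit tangent vector $e$, we have $\theta'=\II(e,e)+\cos\theta\ge\kappa_0$ as long as $\theta\le\pi/2$. Each such line therefore crosses the level $\theta=\pi/2$ transversally, after a length at most $\pi/(2\kappa_0)$. These arcs sweep out a closed disk $R_z$, the region visible from $z$. It has uniformly bounded diameter, and its boundary is smooth and depends smoothly on $z$. On $\partial R_z$, the gradient $\nabla b$ is an outward pointing unit vector.

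\begin{definition}
The \emph{potential} of $f$ is the function $c:S\times\DD\to\mathbb R$ given by
\begin{align*}
c(x,z)&=b(f(x),z) &&\text{if }x\in R_z,\\
c(x,z)&=b(f(x'),z)+r &&\text{if }x=\exp_{x'}(r\nabla b),\ x'\in\partial R_z,\ r\ge0 .
\end{align*}
\end{definition}

\begin{lemma}\label{lm:potential}
The potential is well-defined and $C^2$. Let $x=\exp_{x'}(r\nabla b)$ be as above, let $\nu$ be a unit normal to this ray, and set $\rho=e^{-c(x',z)}$. Let $j$ and $k$ solve $y''+Ky=0$ along the ray, with $j(0)=j'(0)=k(0)=1$ and $k'(0)=0$. Then at $(x,z)$
\begin{equation}\label{eq:hidden}
|\nabla_xc|=1,\qquad\nabla_x^2c=\frac{j'}{j}\,(h-dc^2),\qquad |\nabla_z\partial_\nu c|=\frac\rho j,\qquad \Delta_zc=\rho^2\,\frac kj .
\end{equation}
Moreover $\max(a,1-r)\le j'/j\le1$ and $k'/k\ge a\tanh(ar)$.
\end{lemma}

\begin{proof}
On $\partial R_z$ we have $\nabla^2b=h-db^2$. So when $x'$ moves along $\partial R_z$, the normal part of the resulting Jacobi field is a non-zero multiple of $j$, and $j$ does not vanish because $K<0$. The inclusion of $R_z$ and the rays thus define a local homeomorphism from the plane $R_z\cup(\partial R_z\times[0,\infty))$ to $S$. On this plane $c$ is proper, and $1$-Lipschitz for the pulled-back metric, which is therefore complete. Our map is then a covering, hence a homeomorphism. So $c$ is well-defined, and outside $R_z$ its gradient in $x$ is the unit tangent vector $e$ of the rays.

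On each side of the hypersurface $\{x\in\partial R_z\}$ of $S\times\DD$, the function $c$ is smooth up to the boundary. The two expressions agree on this hypersurface. Their first and second derivatives in the transverse direction $e$ also agree, being $1$ and $0$. Hence $c$ is $C^2$.

Set $A=\nabla_x^2c(\nu,\nu)$, $M=\nabla_z\partial_\nu c$ and $T=\Delta_zc$. Differentiating $|\nabla_xc|^2=1$ twice gives, along the ray,
$$A'=-A^2-K,\qquad M'=-AM,\qquad T'=-|M|^2 .$$
By \eqref{eq:bder} and \eqref{eq:hess}, the initial values are $A=1$, $|M|=\rho$ and $T=\rho^2$. Since $j'k-jk'=1$, this gives \eqref{eq:hidden}. The last inequalities follow by comparison in the Riccati equation.
\end{proof}

\begin{corollary}\label{cor:coarse}
The potential is $1$-Lipschitz in $x$ and subharmonic in $z$, and
\begin{equation}\label{eq:coarse}
d(x,\psi(z))-\frac{\log2}a\ \le\ c(x,z)+\phi(z)\ \le\ d(x,\psi(z)).
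\end{equation}
The minimum of $c(\cdot,z)$ is $-\phi(z)$, and it is attained only at $\psi(z)$.
\end{corollary}

\begin{proof}
The first two assertions follow from \eqref{eq:bder}, \eqref{eq:hess} and \eqref{eq:hidden}. These also give $\nabla_x^2c\ge a(h-dc^2)$ everywhere. Along a unit speed geodesic starting at $\psi(z)$, we thus have $\tanh(at)\le c'(t)\le1$, and the rest follows by integration.
\end{proof}

Consider now two immersions $f_1,f_2$ as in Proposition \ref{pr:rigidity}, normalized so that $\psi_1$ and $\psi_2$ have the same boundary value. These two bi-Lipschitz maps are at bounded distance from each other. By \eqref{eq:coarse}, the function
$$\Theta=c_1-c_2$$
is bounded on $S\times\DD$. It satisfies the following maximum principle.

\begin{lemma}\label{lm:max}
We have $\Theta\le0$.
\end{lemma}

\begin{proof}
Along the rays leaving $R^2_z$, the function $c_2$ grows at unit speed and $c_1$ at most at unit speed. So $\Theta(\cdot,z)$ attains its maximum on $R^2_z$. For $\delta>0$, it follows that $\Theta-\delta\phi_0$ attains its maximum on $S\times\DD$ at a point $(x,z)$ with $x\in R_z^2$. It suffices to show that the value of $\Theta$ at this point has non-positive upper limit as $\delta\to0$.

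At $(x,z)$ we have $\nabla_xc_1=\nabla_xc_2$, and the full Hessian of $\Theta-\delta\phi_0$ is non-positive. For a unit vector $\nu\in T_xS$ orthogonal to $\nabla_xc_2$, set $\alpha=-\nabla^2_x\Theta(\nu,\nu)\ge0$. Then
\begin{equation}\label{eq:schur}
\Delta_z\Theta\le\delta e^{2\phi_0},\qquad|\nabla_z\partial_\nu\Theta|^2\le\alpha\,(\delta e^{2\phi_0}-\Delta_z\Theta).
\end{equation}

\emph{First case: $x$ is interior to $R^2_z$.} The common gradient has norm less than $1$. So $x$ is also interior to $R^1_z$, and the two angles $\theta$ are equal. By \eqref{eq:hess},
$$\cos\theta\,(\II_1-\II_2)=\nabla^2_x\Theta\le0 .$$
The two forms are positive definite and, by the Gauss equation, they have the same determinant. Hence they are equal, and $\alpha=0$. Now \eqref{eq:schur} gives $\nabla_z\partial_\nu c_1=\nabla_z\partial_\nu c_2$. By \eqref{eq:bder} these vectors have norms $e^{-c_1}$ and $e^{-c_2}$, so $\Theta(x,z)=0$.

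\emph{Second case: $x\in\partial R^2_z$.} The common gradient has norm $1$, so $x$ lies at some distance $r\ge0$ along a ray leaving $R^1_z$. Let $\rho_1,j,k$ be given by Lemma \ref{lm:potential} for $f_1$, and set
$$\rho_2=e^{-c_2(x,z)},\qquad y=\frac{\rho_1}{j\rho_2},\qquad \delta'=\frac{\delta e^{2\phi_0}}{\rho_2^2}.$$
Since $R^2_z$ has bounded diameter and $\phi_2\ge\phi_0$, we have $\delta'\le C\delta$ with $C$ independent of $\delta$. By \eqref{eq:hidden},
$$\alpha=1-\frac{j'}j,\qquad|\nabla_z\partial_\nu\Theta|\ge\rho_2|y-1|,\qquad\Delta_z\Theta=\rho_2^2(jky^2-1).$$
So \eqref{eq:schur} gives
\begin{equation}\label{eq:y}
jky^2\le1+\delta',\qquad (y-1)^2\le\alpha\,(1+\delta'-jky^2).
\end{equation}
If $\alpha>0$, the Cauchy--Schwarz inequality yields
$$1=\big((1-y)+y\big)^2\le\Big(\alpha+\frac1{jk}\Big)\Big(\frac{(1-y)^2}\alpha+jky^2\Big)\le\Big(\alpha+\frac1{jk}\Big)(1+\delta').$$
If $\alpha=0$, then $y=1$, and the inequality between the outer terms follows directly from \eqref{eq:y}. Since $j'k-jk'=1$, we have $\alpha+1/(jk)=1-k'/k$. Therefore
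$$a\tanh(ar)\le k'/k\le\delta' .$$
So $r\to0$ as $\delta\to0$. Since $\alpha\le r$, \eqref{eq:y} then gives $y\to1$. Finally $\Theta(x,z)=r-\log(jy)\le r-\log y$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:rigidity}]
By Lemma \ref{lm:max} and symmetry, $c_1=c_2$. Comparing the minima in $x$ gives $\psi_1=\psi_2$. Comparing the Hessians there gives $\II_1=\II_2$. The two immersions have the same fundamental forms, so they are congruent.
\end{proof}

\subsection{A priori estimates}

We now prove estimates for closed surfaces which do not depend on the genus.

\begin{proposition}\label{pr:estimate}
Let $\psi_0:\DD\to(S,h)$ be an $L$-bi-Lipschitz homeomorphism. Assume that a group acts cocompactly by isometries on $\DD$ and on $S$, and that $f$, $\psi$ and $\psi_0$ are equivariant. Then
$$\phi-\phi_0\le C,\qquad d(\psi,\psi_0)\le C,$$
where $C$ depends only on $\epsilon$ and $L$.
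\end{proposition}

In this subsection, constants depend only on $\epsilon$ and $L$. By cocompactness we can define
$$\Lambda=\max(\phi-\phi_0),\qquad N=\max\Big(1,\ \max_z\big[c(\psi_0(z),z)+\phi_0(z)\big]\Big).$$

\begin{lemma}\label{lm:lipschitz}
We have $e^\Lambda\le CN$. In particular $\psi$ is $CN$-Lipschitz.
\end{lemma}

\begin{proof}
Let $x_0=\psi_0(z_0)$ and $d(z_0,z)\le2$. By \eqref{eq:coarse},
$$b(f(x_0),z)\le d(x_0,\psi(z))-\phi(z)\le c(x_0,z)+C\le N-\phi_0(z)+C .$$
So $\|q\|\le CN^2$ by Lemma \ref{lm:schwarzian}.

Move to $0$ a point where $\phi-\phi_0$ is maximal. There $\nabla\phi=0$ and $\nabla^2\phi\le\nabla^2\phi_0=2\,\mathrm{Id}$. Since $-\phi(z)$ is the value of $b(f(\cdot),z)$ at its non-degenerate critical point $\psi(z)$, we have $\nabla_zb=0$ and
$$\nabla^2\phi=-b_{zz}+b_{zx}\,b_{xx}^{-1}\,b_{xz}$$
in terms of real Hessians. By \eqref{eq:bder} and \eqref{eq:hess}, $b_{xx}=\mathrm{Id}+B$, the map $b_{xz}$ is $e^\phi$ times an isometry, and $b_{zz}\le(e^{2\phi}/2+|q|)\,\mathrm{Id}$. If $\kappa$ is the smaller principal curvature, we obtain
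$$e^{2\phi(0)}\Big(\frac1{1+\kappa}-\frac12\Big)\le2+|q(0)| .$$
As $\kappa^2\le1-\epsilon$, the term in parentheses is at least $\epsilon/8$. So $e^{2\Lambda}\le C(1+\|q\|)$. The last assertion follows from $h\le I^*$.
\end{proof}

The next proof follows the scheme of Benoist and Hulin \cite{BH}, with the potential in place of the distance to a harmonic map.

\begin{lemma}\label{lm:BH}
We have $N\le C$.
\end{lemma}

\begin{proof}
We can assume that $N>1$ and that it is attained at $z=0$. Set $x_0=\psi_0(0)$ and $u(z)=c(x_0,z)+\phi_0(z)$. The function $u$ is subharmonic, and
$$u(0)=N,\qquad u(z)\le N+L\,d(0,z),\qquad u(z)\le d(x_0,\psi(z)).$$
Fix $R\ge1$, and let $B_R$ be the ball of radius $R$ around $0$. We assume that $N$ is large compared with $R$, and we will bound $R$.

First, $d(x_0,\psi(z))\ge N/2$ on $B_R$. Otherwise Lemma \ref{lm:lipschitz} gives $u\le3N/4$ on a ball of definite radius contained in $B_{R+1}$. For large $N$, this contradicts the mean value inequality on $B_{R+1}$.

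The plane $(S,h)$ is Gromov hyperbolic, with a constant depending only on $\epsilon$. Denote by $(\cdot|\cdot)$ the Gromov product based at $x_0$, and let $p=\psi(0)$. For $z\in\partial B_R$, the points $p$ and $\psi(z)$ are joined by a path of length at most $CRN$ which stays at distance at least $N/2$ from $x_0$. By \cite[Proposition III.H.1.6]{BrH},
$$(p\,|\,\psi(z))\ge N/2-C\log(CRN)\ge LR\ge(\psi_0(z)\,|\,\psi(z)).$$
Hyperbolicity then gives $(\psi_0(z)\,|\,\psi(z))\le(\psi_0(z)\,|\,p)+C$. Using \eqref{eq:coarse} twice,
\begin{align*}
N-u(z)&\ge c(\psi_0(z),z)-c(x_0,z)\\
&\ge d(\psi_0(z),\psi(z))-d(x_0,\psi(z))-C\ \ge\ R/L-2(\psi_0(z)\,|\,p)-C .
\end{align*}
The left-hand side has non-positive mean on $\partial B_R$.

Let $z^*$ maximize $(\psi_0(z)\,|\,p)$ on $\partial B_R$, and let $\omega(z)$ be the angle at $0$ between $z$ and $z^*$. By hyperbolicity, and since $\psi_0$ distorts Gromov products by bounded multiplicative and additive constants,
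$$(\psi_0(z)\,|\,p)\le(\psi_0(z)\,|\,\psi_0(z^*))+C\le -C\log\sin(\omega(z)/2)+C .$$
The mean of the right-hand side is bounded independently of $R$. Hence $R\le R_0(\epsilon,L)$. With $R=R_0+1$ we reach a contradiction, so $N$ is bounded in terms of $\epsilon$ and $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:estimate}]
The two lemmas bound $N$ and $\Lambda$, and \eqref{eq:coarse} gives $d(\psi,\psi_0)\le N+\Lambda+C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ssc:existence}

It remains to prove existence. As in \cite{BDMS}, we approximate the data by data on closed surfaces.

Choose cocompact, torsion-free Fuchsian groups $\Gamma_n$ acting on $S$, whose Dirichlet domains centered at $0$ exhaust $S$. They exist by residual finiteness. Take the Beltrami coefficient of a quasiconformal extension of $\sigma$, restrict it to the Dirichlet domain, and extend it by $\Gamma_n$-invariance. The boundary values $\sigma_n$ of the normalized solutions are uniformly quasisymmetric, converge to $\sigma$, and conjugate $\Gamma_n$ to Fuchsian groups. The Douady--Earle extensions \cite{DE} $\psi_{0,n}:\DD\to S$ of the $\sigma_n^{-1}$ are equivariant and uniformly bi-Lipschitz. They converge to a bi-Lipschitz extension $\psi_0$ of $\sigma^{-1}$.

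Next, choose smooth $\Gamma_n$-invariant functions $K_n$ with values in $[-1+\epsilon,-\epsilon]$, equal to $K$ on larger and larger balls. Let $h_n$ be the invariant conformal metric of curvature $K_n$ \cite{KW}. It is $e^{2v_n}$ times the Poincar\'e metric, where
$$\Delta_{\HH^2}v_n=-K_ne^{2v_n}-1,\qquad 0\le 2v_n\le\log(1/\epsilon).$$
By elliptic estimates, $v_n$ subconverges smoothly on compact sets. The limit equation has only one bounded solution, by the Omori--Yau maximum principle. So $h_n\to h$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:closed} provides equivariant isometric immersions $f_n$ of $(S,h_n)$, with $\psi_n$ equivariant in the same way as $\psi_{0,n}$. By Proposition \ref{pr:estimate},
$$0\le\phi_n-\phi_0\le C,\qquad d(\psi_n,\psi_{0,n})\le C .$$
So the preimages under $\psi_n$ of the unit balls of $(S,h_n)$ have bounded diameter, and these balls have bounded area for $I_n^*$. The area form of $I_n^*$ is $1+\tr B_n+\det B_n$ times that of $h_n$. The integral of the mean curvature over unit balls is therefore uniformly bounded. By Theorem \ref{thm:labourie}, after normalization, a subsequence of $f_n$ converges smoothly to an isometric immersion $f$ of $(S,h)$.

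Since $I_n^*\to I^*$, the maps $\psi_n$ and their inverses are locally equi-Lipschitz. They subconverge to a homeomorphism $\psi$ and its inverse, and $d(\psi,\psi_0)\le C$. The map $G\circ\psi$ is the limit of the holomorphic maps $F_n$, so it is holomorphic, and it is locally injective.

Suppose that $|B(x_k)|\to\infty$ for a sequence of points $x_k$. By the bounds on the derivatives of $K$, the pointed surfaces $(S,h,x_k)$ subconverge smoothly. The bound on the integral of the mean curvature over unit balls still holds for $f$, so Theorem \ref{thm:labourie} gives a contradiction. Hence $f$ has bounded principal curvatures, and its conformal structure at infinity is $\sigma$. Uniqueness is Proposition \ref{pr:rigidity}.
\end{proof}

\section{Application}

We now turn to grafting. Let $\lambda$ be a bounded lamination, and identify $X$ with $\DD$. Visible regions can now be unbounded and the surface is not smooth, so the maximum principle needs a separate proof.

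\begin{definition}
The \emph{potential} $c(\cdot,z)$ of $\lambda$ is the Busemann function of $z$ in the CAT$(-1)$ space $E$, normalized to equal $b(\dev(\cdot),z)$ on the half-space bounded by $U_z$. We mostly restrict it to $\partial E=\HH^2$.
\end{definition}

\begin{lemma}\label{lm:pleated}
\begin{enumerate}
\item We have $c(x,z)\ge b(f(x),z)$, with equality if $x\in\Sigma_\zeta$ and $z\in\overline{U_\zeta}$ for some $\zeta$. In that case we say that $x$ is \emph{visible} from $z$.
\item Let $x_0$ be not visible from $z_0$. There are a point $\zeta$ with $z_0\in\partial U_\zeta$, and a closed half-plane $H$ bounded by a leaf in $\Sigma_\zeta$, with the following properties. The interior of $H$ contains $x_0$ but not $\psi(z_0)$. For all $x\in H$ and all $z$ in a neighborhood of $z_0$, we have $c(x,z)\ge b(f_\zeta(x),z)$, with equality for $z=z_0$.
\item The function $\ell=e^{c(\cdot,z)}$ satisfies $\ell''\ge\ell$ along the geodesics of $\HH^2$, and Corollary \ref{cor:coarse} holds with $a=1$.
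\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $\dev$ is $1$-Lipschitz. In the visible case, the ray from $f(x)$ to $F(z)$ lifts to the closed half-space bounded by $U_\zeta$.

(2) Let $\zeta$ move from $z_0$ along the preimage under $\psi$ of the segment $[\psi(z_0),x_0]$. Since $x_0$ is not visible, there is a first $\zeta$ with $z_0\in\partial U_\zeta$, and $x_0\notin\Sigma_\zeta$. The point $z_0$ lies on an arc of $\partial U_\zeta$ cut off by a leaf $l$ bounding $\Sigma_\zeta$, or equal to it. The normal rays to the plane of $U_\zeta$ along $l$ separate $E$ into two parts, and our path has reached this wall before arriving above $x_0$. Let $H$ be the half-plane bounded by $l$ in the part which does not contain $z_0$. Its interior contains $x_0$ and not $\psi(z_0)$.

Define $\Psi:E\to\HH^3$ as $\dev$ on the part containing $z_0$. On the other part, send the point at height $t$ on a normal ray from $x$ to the point at height $t$ on the normal to $f_\zeta(\HH^2)$ at $f_\zeta(x)$. The two definitions agree on the wall, and $\Psi$ is $1$-Lipschitz because it collapses the bending. This gives the inequality. For $x\in H$, the ray from $f_\zeta(x)$ to $F(z_0)$ crosses $f(l)$. It is the image under $\Psi$ of a path of the same length, which runs in $H$ and then in the half-space bounded by $U_\zeta$. This gives the equality.

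(3) The inequality $\ell''\ge\ell$ holds for Busemann functions in CAT$(-1)$ spaces. The minimum of $c(\cdot,z)$ on $\HH^2$ is $-\phi(z)$, attained at the foot $\psi(z)$ of the normal ray. Hence $c+\phi\ge\log\cosh d(\cdot,\psi(z))$, which gives \eqref{eq:coarse}. By (1) and (2), the continuous function $c(x,\cdot)$ is touched from below at each point by a function $b(p,\cdot)$. So it is subharmonic.
\end{proof}

\begin{proposition}\label{pr:injective}
If $\lambda_1,\lambda_2$ are bounded and $\sigma_{\lambda_1}=\sigma_{\lambda_2}$, then $\lambda_1=\lambda_2$.
\end{proposition}

\begin{proof}
We can assume that $d(\psi_1,\psi_2)$ is bounded. Then $\Theta=c_1-c_2$ is bounded, and we first show that $m=\sup\Theta\le0$.

Fix $o\in\HH^2$. Since $c_i(x,z)-d(o,x)=c_i(o,z)-2(x|z)_o$, where the Gromov product is taken in $E_i$, this function extends continuously to $\overline{\HH^2}\times\DD$, and so does $\Theta$. Take a maximizing sequence $(x_n,z_n)$, move $z_n$ to $0$ and $\psi_1(z_n)$ to $o$, and pass to a limit as in Section \ref{ssc:graft}. In CAT$(-1)$ spaces, bounded Gromov products are uniformly approximated by those of points at bounded distance from $o$. So the functions $\Theta$ converge uniformly on $\overline{\HH^2}\times K$ for each compact set $K\subset\DD$. Replacing our laminations by the limits, we can assume that $m$ is attained at a point $(\eta,z_0)\in\overline{\HH^2}\times\DD$.

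\emph{First case: $\Theta(\cdot,z_0)$ attains the value $m$ in $\HH^2$.} By Lemma \ref{lm:pleated} for $\lambda_2$, such a maximum point lies in a set $P$, equal to some $\Sigma_\zeta$ or to a half-plane $H$, on which $e^{c_2}$ solves $\ell''=\ell$. On $P$, the function $g=e^{c_1}-e^{m+c_2}$ is non-positive and satisfies $g''\ge g$. So it vanishes on every segment of $P$ which contains a zero of $g$ in its interior. It follows that $\Theta(\cdot,z_0)=m$ on a complete geodesic $l\subset\Sigma^2_\zeta$, for some $\zeta$ with $z_0\in\overline{U^2_\zeta}$. We parameterize $l$ by arc length $s$.

By Lemma \ref{lm:pleated} for $\lambda_1$, there is a $1$-Lipschitz curve $\gamma$ in $\HH^3$, defined on some interval, such that $c_1(l(s),z)\ge b_1(\gamma(s),z)$ for $z$ near $z_0$, with equality at $z_0$. Therefore
$$b_1(\gamma(s),z)-b_2(f_2(l(s)),z)\le m\qquad\text{for $z\in\overline{U^2_\zeta}$ near $z_0$},$$
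with equality at $z_0$ for every $s$. The $z$-derivative of the left-hand side at $z_0$ thus vanishes in all directions if $z_0\in U^2_\zeta$, and in the direction of $\partial U^2_\zeta$ otherwise. In the latter situation $\nabla_z\partial_sb_2$ is tangent to $\partial U^2_\zeta$, by the symmetry in the plane of $U^2_\zeta$. Differentiating in $s$ and using \eqref{eq:bder}, we get for almost every $s$
$$e^{-c_2}\sqrt{1-(\partial_sc_2)^2}\le e^{-c_1}\sqrt{1-(\partial_sc_1)^2}.$$
Here $\partial_sc_1=\partial_sc_2$. Moreover $|\partial_sc_2|<1$, because $c_2$ is a Busemann function along $f_2(l)$ which tends to $+\infty$ at both ends. Hence $m=c_1-c_2\le0$.

\emph{Second case: the value $m$ is not attained in $\HH^2\times\{z_0\}$.} Then $\eta\in\partial\HH^2$. Let $x_t$ be the ray from $\psi_2(z_0)$ to $\eta$. All its points are visible from $z_0$ for $\lambda_2$. Otherwise $\eta$ is interior to the ideal arc of a half-plane $H$ as in Lemma \ref{lm:pleated}. Then $H$ contains a ray ending at $\eta$ along which $c_2$ grows at unit speed, and $\Theta\ge m$ on this ray, a contradiction.

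Set $\hat c_i(z)=\lim_{x\to\eta}\,[c_i(x,z)-c_i(x,z_0)]$. The $1$-Lipschitz curve $f_2(x_t)$ satisfies $b_2(f_2(x_t),z_0)=t+O(1)$. So it subconverges to an ideal point other than $F_2(z_0)$, which we normalize to be $\infty$. The points $x_t$ lie in sets $\Sigma^2_{\zeta_t}$ with $z_0\in\overline{U^2_{\zeta_t}}$, and the round disks $F_2(U^2_{\zeta_t})$ have spherical diameter bounded below. Along a subsequence, there is therefore a small round disk $V$, with $z_0\in\overline V$, each point of which lies in $U^2_{\zeta_t}$ for large $t$. By \eqref{eq:b},
$$\hat c_2=-\log|F_2'/F_2'(z_0)|\qquad\text{on }V .$$
For $\lambda_1$, apply the lower bounds of Lemma \ref{lm:pleated} along the ray from $\psi_1(z_0)$ to $\eta$. This ray is either visible, or eventually contained in a single half-plane $H$. After a similar normalization of $F_1$, we get $\hat c_1\ge-\log|F_1'/F_1'(z_0)|$ near $z_0$. Hence, near $z_0$,
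$$v:=\hat c_2+\log|F_1'/F_1'(z_0)|\ \ge\ \hat c_2-\hat c_1=m-\Theta(\eta,\cdot)\ \ge\ 0 .$$
The function $v$ vanishes at $z_0$ and is harmonic on $V$.

Choose $p$ on the geodesic of $E_2$ from $\eta$ to $z_0$, in the interior of the half-space bounded by $U^2_{z_0}$. The triangle inequality gives $\hat c_2(z)\le b_2(\dev p,z)-b_2(\dev p,z_0)$ near $z_0$. So $v$ is also touched from above at $z_0$ by a smooth function, and $v=O(|z-z_0|^2)$. By Harnack's inequality, $v=0$ on $V$. Thus $F_1'/F_2'$ is constant, and the two projective structures coincide. Then $\psi_1$ and $\psi_2$ differ by an isometry of $\HH^2$ with bounded displacement, which must be the identity. So $\Theta=0$, and the second case does not occur.

We have shown that $m\le0$. By symmetry, $c_1=c_2$ for the original laminations, and comparing the minima in $x$ gives $\psi_1=\psi_2$. For $x=\psi_1(0)$ and $z$ near $0$, we get $b_1(f_1(x),z)=b_2(f_2(x),z)$. By \eqref{eq:bder}, $F_1$ and $F_2$ have the same Schwarzian derivative. Hence $\lambda_1=\lambda_2$.
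\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graft}]
Only surjectivity remains. Let $\sigma\in\cT$, and take $\Gamma_n$, $\sigma_n$ and $\psi_{0,n}$ as in Section \ref{ssc:existence}. For a fixed closed hyperbolic surface, grafting is a homeomorphism from the space of measured laminations to the Teichm\"uller space \cite[Theorem 1.1]{DW}. So there are $\Gamma_n$-invariant laminations $\lambda_n$ with $\sigma_{\lambda_n}=\sigma_n$.

Proposition \ref{pr:estimate} applies to the corresponding pleated surfaces. Indeed, its proof uses only Corollary \ref{cor:coarse}, the inequality $\phi\ge\phi_0$, the fact that $\psi$ is $e^\Lambda$-Lipschitz, and the bound $e^{2\Lambda}\le C(1+\|q\|)$. These are provided by Lemma \ref{lm:pleated} and Section \ref{ssc:graft}. Hence $d(\psi_n,\psi_{0,n})\le C$. By compactness, a subsequence of $\lambda_n$ converges to a bounded lamination $\lambda$ with $d(\psi,\psi_0)\le C$, so that $\sigma_\lambda=\sigma$.
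\end{proof}

This extends the bijection of Dumas and Wolf to all hyperbolic surfaces, including those of infinite type.

\begin{corollary}
For every complete, oriented hyperbolic surface $Y=\HH^2/\Gamma$, grafting is a bijection from the set of bounded measured laminations on $Y$ to the quasiconformal Teichm\"uller space of $Y$.
\end{corollary}

\begin{proof}
This Teichm\"uller space is the set of points of $\cT$ fixed by precomposition with $\Gamma$. Since $\sigma_{\gamma^*\lambda}=\sigma_\lambda\circ\gamma$, Theorem \ref{thm:graft} shows that $\sigma_\lambda$ is such a point exactly when $\lambda$ is $\Gamma$-invariant.
\end{proof}

\end{document}
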